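\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\hMod}{\widehat{\mathrm{Mod}}}
\newcommand{\GT}{\widehat{GT}}
\newcommand{\hpi}{\widehat\pi_1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
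\newcommand{\cala}{\mathcal A}
\newcommand{\calb}{\mathcal B}
\newcommand{\calc}{\mathcal C}
\newcommand{\cl}[1]{\overline{\langle #1\rangle}}

\title[Braid groups and finite quotients]{Braid groups, finite quotients,\\ and anabelian geometry without Galois actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hom-form of Grothendieck's anabelian conjecture for the moduli spaces $M_{0,n}$, $n\geq5$, over the complex numbers. Up to the Grothendieck--Teichm\"uller group $\GT$, every non-degenerate open homomorphism from the profinite fundamental group of a variety to that of $M_{0,n}$ comes from a unique morphism. As applications, we compute the abstract commensurator of a profinite braid group modulo its centre, show that two of its finite index subgroups are isomorphic only when they are $\GT$-conjugate, and obtain profinite rigidity theorems for four families of Artin groups.
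\end{abstract}
\maketitle

\section{Introduction}

Four families of Artin groups are essentially mapping class groups of spheres. For $n\geq5$, let $\Mod_n$ be the orientation-preserving mapping class group of a sphere with $n$ marked points. The central quotients of the spherical Artin groups $\cala_{n-2}$ and $\calb_{n-2}$, and the affine Artin groups $\widetilde\cala_{n-3}$ and $\widetilde\calc_{n-3}$, have finite index in $\Mod_n$ \cite{CC}. Here $\cala_{n-2}$ is the braid group on $n-1$ strands. The pure subgroup $\Gamma_n\leqslant\Mod_n$ is the fundamental group of the moduli space $M_n=M_{0,n}$. We write $\Pi_n$ for its profinite completion.

Korkmaz, following Ivanov, proved that every isomorphism between finite index subgroups of $\Mod_n$ is induced by a homeomorphism \cite{Iva,Kor}. Profinite completions have many more symmetries, because Drinfeld's group $\GT$, which contains $\mathrm{Gal}(\overline\QQ/\QQ)$, acts on them \cite{Dri,HS}. Hoshi--Minamide--Mochizuki \cite{HMM} proved that $\Out(\Pi_n)=\GT\times\sym(n)$, so that there is an exact sequence
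\[1\to\hMod_n\to\Aut(\Pi_n)\to\GT\to1.\]
If $\Lambda\leqslant\Mod_n$ has finite index and $\Psi\in\Aut(\Pi_n)$, we call $\Mod_n\cap\Psi\overline\Lambda\Psi^{-1}$ a \emph{$\GT$-conjugate} of $\Lambda$. It has the same finite quotients as $\Lambda$. Our first theorem says that there are no other coincidences.

\begin{thmx}\label{thmx:iso}
Let $m,n\geq5$ and let $\phi\colon U\to U'$ be an isomorphism between open subgroups of $\hMod_m$ and $\hMod_n$. Then $m=n$, and $\phi$ is conjugation by a unique element of $\Aut(\Pi_n)$. In particular:
\begin{enumerate}
\item two finite index subgroups of $\Mod_n$ have the same finite quotients if and only if they are $\GT$-conjugate;
\item for every open $U\leqslant\hMod_n$, the group $\Out(U)$ is an extension of a finite index subgroup of $\GT$ by a finite group.
\end{enumerate}
\end{thmx}

Hughes--Ng--Ragosta--Scherich--Verberne \cite{HNRSV} and Gavazzi--Haladjian--Paris \cite{GHP} recently showed that finite quotients distinguish the irreducible spherical Artin groups from one another. For the four families above, Theorem~\ref{thmx:iso} settles the same problem for all finite index subgroups. The closest earlier results are \cite{HMM} and Minamide--Nakamura's computation for profinite braid groups \cite{MN}, which concern automorphisms of the whole group. Mochizuki--Tamagawa \cite{MT} treat open subgroups of configuration space groups in higher genus, and Boggi--Funar \cite{BF} treat automorphisms assumed to preserve Dehn twists. If, as conjectured, $\GT=\mathrm{Gal}(\overline\QQ/\QQ)$, then (1) says that finite covers of $M_n$ with isomorphic profinite fundamental groups are Galois conjugate.

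\subsection{Finite quotients and morphisms}
Theorem~\ref{thmx:iso} is a consequence of a statement about arbitrary varieties. Grothendieck \cite{Gro} predicted that, for targets such as hyperbolic curves and $M_n$, dominant morphisms correspond to open \emph{Galois-equivariant} homomorphisms of profinite fundamental groups. Mochizuki proved this for curves \cite{Moc99}. For curves the Galois action is indispensable, since the profinite group alone sees only the topological type. We show that for $M_n$ it can be discarded.

A \emph{variety} will be smooth, connected, quasi-projective and complex, and $\hpi Y$ denotes the profinite completion of $\pi_1Y$. A homomorphism $\phi\colon\hpi Y\to\Pi_n$ is \emph{non-degenerate} if, for some prime $\ell$, the induced map $H^{n-3}(\Pi_n;\QQ_\ell)\to H^{n-3}(Y^\circ;\QQ_\ell)$ is non-zero for every dense Zariski open $Y^\circ\subseteq Y$.

\begin{thmx}\label{thmx:hom}
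Let $Y$ be a variety, let $n\geq5$, and let $\phi\colon\hpi Y\to\Pi_n$ be a continuous homomorphism with open image. Suppose that
\begin{enumerate}
\item[(a)] $\phi$ is non-degenerate, or
\item[(b)] the kernel of $\phi$ is topologically finitely generated.
\end{enumerate}
Then there are a unique morphism $u\colon Y\to M_n$ and a unique $\sigma\in\GT$ such that $\phi=\sigma\circ u_*$ up to conjugacy. The morphism $u$ is dominant in case \textup{(a)}, and also whenever $n=5$.
\end{thmx}

Conversely, if $u$ is dominant then $\sigma\circ u_*$ is open and non-degenerate, because non-zero logarithmic forms are non-zero in cohomology. Hence there is a bijection
\[\{\text{dominant morphisms }Y\to M_n\}\times\GT\;\longleftrightarrow\;\{\text{open non-degenerate }\hpi Y\to\Pi_n\}/\text{conjugacy}.\]
Nothing is assumed about inertia groups or about the field of definition of $Y$. Some hypothesis such as (a) or (b) is needed, as one sees by taking $Y$ to be a curve. For discrete fundamental groups, related rigidity theorems were proved with harmonic maps by Daskalopoulos--Mese \cite{DM}.

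\subsection{Profinite rigidity}
Nyberg-Brodda \cite{NB} showed that braid groups are not profinitely rigid. In the positive direction, Hughes--Llosa Isenrich--Py--Stover--Vidussi \cite{HLIPSV} proved rigidity for products of surface groups within a class of groups coming from algebraic geometry. We obtain a result of that kind for groups which are not virtually products.

\begin{thmx}\label{thmx:rigid}
Let $n\geq5$, let $\Lambda\leqslant\Mod_n$ have finite index, and let $G$ be a residually finite group with $\widehat G\cong\widehat\Lambda$. Suppose that a finite index subgroup of $G$ is the fundamental group of a variety $Y$. If $n\geq6$, suppose also that $Y$ is aspherical and that $\pi_1Y$ is good in the sense of Serre. Then $G$ is isomorphic to a $\GT$-conjugate of $\Lambda$.

If $\Lambda$ is $\widetilde\cala_{n-3}$, $\widetilde\calc_{n-3}$, or the central quotient of $\cala_{n-2}$ or $\calb_{n-2}$, then $G\cong\Lambda$.
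\end{thmx}

Without the extra hypothesis for $n\geq6$, we still find that a finite index subgroup of $G$ embeds in $\Gamma_n$, but we do not know that the image has finite index. Our proofs use the forgetful maps between moduli spaces, and they leave the following open.

\begin{question}
Is there an analogue of Theorem~\ref{thmx:iso} for the remaining spherical and affine Artin groups?
\end{question}

\subsection{Proof strategy of Theorem~\ref{thmx:hom}}
Each forgetful map $M_n\to M_4$ gives an open homomorphism from $\hpi Y$ to a free profinite group. By Arapura's theorem it factors through some algebraic curve. The difficulty is that this curve has, a priori, nothing to do with $M_4$.

The first key observation is that the diagonal supplies the missing structure. The space $M_5$ is the complement of the diagonal in $M_4\times M_4$. In a finite cover, the diagonal breaks up into the graphs of the deck transformations. We show that the cohomology class of each graph forces the existence of an algebraic correspondence, and then of an automorphism, on the side of $Y$. These automorphisms reconstruct the entire tower of covers of $M_4$, and so produce $u$. The idea of extracting information from the class of the diagonal appears, with a Galois action present, in \cite{Moc07}.

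At this point $\phi$ and $u_*$ are known to match only after forgetting points. The second key observation is that a non-trivial Brunnian element of $\Pi_n$ cannot commute with a lift of a Dehn twist. We prove this with a profinite tree, in the manner of Wilton--Zalesskii \cite{WZ}. It allows us to check relations after forgetting points, and thereby to build $\sigma$.

\subsection{Paper outline}
Section~\ref{sec:prelims} collects background. Section~\ref{sec:pairs} treats pairs of points on a closed surface, and Section~\ref{sec:morphism} constructs $u$. Section~\ref{sec:twists} is about Dehn twists. Theorems~\ref{thmx:hom}, \ref{thmx:iso} and \ref{thmx:rigid} are proved in Sections~\ref{sec:hom}, \ref{sec:iso} and \ref{sec:rigid}, respectively.

\section{Preliminaries}\label{sec:prelims}

\subsection{Profinite groups}
For profinite groups, homomorphisms are continuous, subgroups are closed, and finite generation is topological. A homomorphism is \emph{open} if its image is open.

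\begin{lemma}\label{lem:free}
Let $F$ be a non-abelian finitely generated free profinite group.
\begin{enumerate}
\item Open subgroups of $F$ have trivial centraliser, and a member of a basis generates a malnormal subgroup.
\item A finitely generated normal subgroup of infinite index in $F$ is trivial. The same holds in the completion of a closed hyperbolic surface group.
\item Let $L\leqslant F$ be finitely generated and normalised by $x\in F$. If some homomorphism defined on $F$ kills $L$ and sends $x$ to a generator of a copy of $\hZ$, then $L=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2) see \cite[Chapters 8 and 9]{RZ} and \cite[\S1]{MT}. For (3), suppose $L\neq1$. Some open $L_0\leqslant L$ maps onto $\Z/\ell$ for a prime $\ell$. A power of $x$ normalises $L_0$, and its $\ell$-part gives a subgroup $L_0\rtimes\Z_\ell$ of $F$. Since $H^1(L_0;\FF_\ell)$ is finite and non-zero, we have $H^1(\Z_\ell;H^1(L_0;\FF_\ell))\neq0$. Thus $H^2(L_0\rtimes\Z_\ell;\FF_\ell)\neq0$, whereas $F$ has cohomological dimension one.
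\end{proof}

\subsection{Moduli spaces}
For a finite set $N$ with $|N|\geq4$, let $M_N$, $\Gamma_N$ and $\Pi_N$ be as above, with marked points indexed by $N$. For $J\subseteq N$ with $|J|\geq4$, write $p_J$ for the forgetful map, on spaces or on groups. Placing the points $1,2,3$ at $0,1,\infty$ gives coordinates $x_4,\dots,x_n$ on $M_n$. In particular, $M_4=\CC\smallsetminus\{0,1\}$.

Suppose $|N|\geq5$. The kernel $K_i$ of $p_{N-i}\colon\Pi_N\to\Pi_{N-i}$ is the completion of the fundamental group of the sphere punctured at $N-i$. Its peripheral generators are, up to a sign convention, Dehn twists $T_{ij}$ about curves enclosing only $i$ and $j$. The centraliser of $T_{ij}$ surjects onto $\Pi_{N-i}$. The \emph{Brunnian subgroup} is
\[B_N=\bigcap_{i\in N}K_i.\]

As an iterated extension of finitely generated free groups, $\Gamma_N$ is good. Open subgroups of $\Pi_N$ have cohomological dimension $|N|-3$ and trivial centraliser. Hence an automorphism of $\Pi_N$ which is trivial on an open subgroup is trivial. The ring $H^*(M_n)$ is generated by the logarithmic classes of the units $x_j$, $1-x_j$ and $x_j-x_k$. Its top degree is spanned by products $\omega_4\cdots\omega_n$ of degree one classes, with $\omega_k$ pulled back from $M_k$.

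Dehn twists are always about essential non-peripheral curves. For $|N|=4$ they are the conjugates of the three peripheral generators of $\pi_1M_4$. We use two classical results, valid for $n\geq5$.

\begin{thm}[{\cite{Luo}}]\label{thm:Luo}
The group $\Gamma_n$ is presented by all Dehn twists, subject to the lantern relations and the commutation of twists about disjoint curves.
\end{thm}

\begin{thm}[{\cite{Kor}}]\label{thm:Kor}
Every isomorphism between finite index subgroups of $\Mod_n$ is conjugation by a mapping class, possibly orientation-reversing.
\end{thm}

\begin{defn}
An automorphism of $\Pi_N$ is \emph{special of exponent $\lambda\in\hZ^\times$} if it sends every Dehn twist $T$ to a conjugate of $T^\lambda$.
\end{defn}

A special automorphism acts on first homology by the scalar $\lambda$. For $n\geq5$ we have $\Out(\Pi_n)=\GT\times\sym(n)$ by \cite[Corollary C]{HMM}. Here $\GT$ acts on first homology by scalars and no non-trivial permutation does. So the outer class of a special automorphism lies in $\GT$.

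\begin{lemma}\label{lem:scalar}
Let $f,f'\colon Y\to M_4$ be non-constant morphisms and let $\lambda,\lambda'\in\hZ^\times$. If $\lambda f^*=\lambda'f'^*$ on $H^1(M_4;\hZ)$, then $f=f'$ and $\lambda=\lambda'$.
\end{lemma}
\begin{proof}
A unit on $Y$ is determined up to a constant by its class in $H^1(Y;\Z)$. The classes of $f$ and $f'$ are integral and non-zero, so $\lambda/\lambda'\in\QQ\cap\hZ^\times=\{\pm1\}$. Thus $f'=af^{\epsilon}$ and $1-f'=b(1-f)^{\epsilon}$ with $\epsilon=\lambda/\lambda'$ and $a,b\in\CC^\times$. As $f$ is non-constant, this forces $\epsilon=a=b=1$.
\end{proof}

\subsection{Pencils}
A \emph{pencil} is a surjective morphism $f\colon Y\to C$ to a smooth curve, with connected general fibre. The image $L_f$ in $\pi_1Y$ of the fundamental group of a general fibre is finitely generated and normal. The quotient $\pi_1Y/L_f$ is the fundamental group of an orbifold with underlying curve $C$. The next lemma is a variant of the profinite Siu--Beauville theorem of \cite{HLIPSV}.

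\begin{lemma}\label{lem:pencil}
Every open homomorphism $\rho\colon\hpi Y\to\Pi_4$ factors through $f_*\colon\hpi Y\to\hpi C$ for some pencil $f$.
\end{lemma}
\begin{proof}
The image $F$ of $\rho$ is free of rank $r\geq2$. Fix an odd prime $\ell$ and an embedding $\QQ_\ell\to\CC$. Every continuous character $\chi\colon F\to1+\ell\Z_\ell$ has $H^1(F;\QQ_\ell(\chi))\neq0$. Since $\pi_1Y$ has dense image in $F$, it follows that $H^1(Y;\CC_{\chi\rho})\neq0$.

The set of characters of $\pi_1Y$ with non-zero first cohomology is Zariski closed. It therefore contains a torus of positive dimension through the identity, containing a finite index subgroup of the characters $\chi\rho$. By Arapura's theorem \cite{Ara}, such a torus lies in $f^*\mathrm{Hom}(\pi_1C,\CC^\times)$ for a pencil $f$. So $\rho(L_f)$ lies in the kernel of $F\to\Z_\ell^r$, and is trivial by Lemma~\ref{lem:free}(2). Finally, $F$ is torsion-free, so $\rho$ kills the orbifold points.
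\end{proof}

\section{Pairs of points on a closed surface}\label{sec:pairs}

In this section $S$ is a closed oriented surface of genus $g\geq2$, with fundamental group $\pi$, and $E=H^1(S;\CC)$. Let $\Conf_2(S)$ be the complement of the diagonal in $S\times S$. Fix a prime $\ell$ and an embedding $\QQ_\ell\to\CC$. A homomorphism $\rho\colon\hpi Y\to\widehat\pi$ then induces a map $\rho^*\colon E\to H^1(Y;\CC)$, which is injective if $\rho$ is open.

\begin{lemma}\label{lem:unique}
Let $v\colon Y\to C$ and $v'\colon Y\to C'$ be non-constant morphisms to compact curves of genus at least two. If $v^*H^1(C;\CC)=v'^*H^1(C';\CC)$, then $v'=\iota v$ for an isomorphism $\iota\colon C\to C'$. Moreover, $\iota$ is determined by its action on $H^1$.
\end{lemma}
\begin{proof}
By Hodge theory, $v$ and $v'$ pull back the same space of holomorphic forms. The field $\CC(C)$ is generated by the non-constant ratios $r$ of holomorphic forms together with the functions $\xi/dr$, for $\xi$ holomorphic. So $v$ and $v'$ define the same subfield of $\CC(Y)$. Lastly, $\Aut(C)$ acts faithfully on $H^1(C;\CC)$.
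\end{proof}

\begin{prop}\label{prop:pairs}
Let $\rho\colon\hpi Y\to\hpi\Conf_2(S)$ be a homomorphism with components $\rho_1,\rho_2\colon\hpi Y\to\widehat\pi$. Suppose that $\rho_i=\bar\rho_i\circ f_{i*}$, where $f_i\colon Y\to C_i$ is a morphism to a smooth curve, $\bar\rho_i$ is open, and $(f_1,f_2)$ is dominant. Then there are a compact curve $C$, an isomorphism $\alpha\colon E\to H^1(C;\CC)$, and non-constant morphisms $v_i\colon Y\to C$ factoring through $f_i$, such that
\[\rho_i^*=v_i^*\circ\alpha\qquad(i=1,2).\]
\end{prop}
\begin{proof}
Write $A_i=\bar\rho_i^*\colon E\to H^1(C_i;\CC)$, and let $\overline C_i$ be the compactification of $C_i$. It suffices to factor the injections $A_i$, and for this we may remove finitely many points from $C_i$.

\smallskip\noindent\emph{Step 1: a quotient of $\pi_1\Conf_2(S)$.}
The cover of $\Conf_2(S)$ with group $\pi\times\pi$ is $\mathbb R^4$ minus a family of disjoint planes indexed by $\pi$. Its first homology is $\Z[\pi]$, with $\pi\times\pi$ acting by left and right multiplication. Modulo the square of the augmentation ideal this module is $\Z\oplus H_1(S)$, with the action
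\begin{equation}\label{eq:action}
(\gamma_1,\gamma_2)\cdot(m,\nu)=\bigl(m,\ \nu+m([\gamma_2]-[\gamma_1])\bigr).
\end{equation}
So $\pi_1\Conf_2(S)$ maps onto an extension of $\pi\times\pi$ by $\Z\oplus H_1(S)$. The resulting central extension by $\Z$ has, up to sign, the class of the diagonal in $H^2(S\times S)$. Since $\pi\times\pi$ is good, these extensions remain exact after completion \cite[I.2.6]{Ser}. We regard $\rho$ as a map to the corresponding extension of $\widehat\pi\times\widehat\pi$ by $\Z_\ell\oplus H_1(S;\Z_\ell)$.

\smallskip\noindent\emph{Step 2: the class of the diagonal.}
Choose a surface in $Y$ dominating $C_1\times C_2$. Let $f\colon\Sigma\to C_1\times C_2$ be the normalisation of $C_1\times C_2$ in its function field. After shrinking the $C_i$, they are affine, $\Sigma$ is smooth, and there is a smooth divisor $D\subset\Sigma$ such that $\Sigma\smallsetminus D$ maps to $Y$. We may also assume that each component $D_j$ of $D$ dominates both $C_1$ and $C_2$. A meridian $h_j$ of $D_j$ dies in $\pi_1(C_1\times C_2)$. Hence $\rho(h_j)=(m_j,\nu_j)\in\Z_\ell\oplus H_1(S;\Z_\ell)$.

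Let $c\in H^2(C_1\times C_2;\Z_\ell)$ be the pullback of the class of the central extension. Since $H^2(C_i)=0$, we have
\[c=\pm\sum_kA_1(e_k)\otimes A_2(e_k^*)\in H^1(C_1)\otimes H^1(C_2),\]
where $(e_k)$ and $(e_k^*)$ are dual bases of $E$ for the cup product. The map $\rho$ splits the central extension over $\Sigma\smallsetminus D$, and the splitting takes the value $m_j$ on $h_j$. The Gysin sequence therefore gives $f^*c=\pm\sum_jm_j[D_j]$. Pushing forward along the finite map $f$ yields
\begin{equation}\label{eq:class}
(\deg f)\sum_kA_1(e_k)\otimes A_2(e_k^*)=\pm\sum_jm_j\,f_*[D_j].
\end{equation}
The left side is non-zero, so some $m_j$ is non-zero. Each $f_*[D_j]$ is the $H^1\otimes H^1$ component of the class of a cycle in $\overline C_1\times\overline C_2$. It follows that $A_i(E)\subseteq H^1(\overline C_i;\CC)$.

\smallskip\noindent\emph{Step 3: the correspondences.}
Suppose $m_j\neq0$. Every loop in $D_j$ can be pushed off to a loop $\gamma$ which commutes with $h_j$. By \eqref{eq:action}, $\rho_1(\gamma)$ and $\rho_2(\gamma)$ have the same class in $H_1(S;\Z_\ell)$. Hence, for every $e\in E$, the classes $A_1(e)$ and $A_2(e)$ have the same pullback to $D_j$. The same is then true on the compactification $\overline D_j$.

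Write $A_i(e_k)=\omega_k^i+\overline{\eta_k^i}$, with $\omega_k^i$ and $\eta_k^i$ holomorphic forms on $\overline C_i$. List these forms as $\xi^i_1,\dots,\xi^i_{4g}$, in the same order for $i=1,2$. Then $\xi_k^1$ and $\xi_k^2$ have the same pullback to $\overline D_j$ whenever $m_j\neq0$. As $A_i$ is injective, the forms span a space of dimension at least $g\geq2$. We may therefore assume that $r_i=\xi_2^i/\xi_1^i$ is non-constant. The rational maps
\[\bigl(r_i,\ \xi_1^i/dr_i,\ \dots,\ \xi_{4g}^i/dr_i\bigr)\colon\overline C_i\dashrightarrow\CC^{4g+1}\]
agree on each $D_j$ with $m_j\neq0$, so they have the same image curve. Let $C$ be its smooth compact model, with the induced maps $w_i\colon\overline C_i\to C$.

By construction, $\xi_k^1$ and $\xi_k^2$ are pullbacks of one and the same form on $C$, which is necessarily holomorphic. Thus $A_i=w_i^*\circ\alpha$ for a single injection $\alpha\colon E\to H^1(C;\CC)$. Moreover, $w_1\times w_2$ maps $f(D_j)$ into the diagonal of $C\times C$ whenever $m_j\neq0$.

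\smallskip\noindent\emph{Step 4: surjectivity.}
Push \eqref{eq:class} forward along $w_1\times w_2$. We find that the non-zero tensor $\sum_k\alpha(e_k)\otimes\alpha(e_k^*)$ is a multiple of the $H^1\otimes H^1$ component of the diagonal of $C\times C$. That component is a non-degenerate tensor, so $\alpha$ is onto. Take $v_i=w_if_i$.
\end{proof}

\section{Constructing the morphism}\label{sec:morphism}

\subsection{Five points}
We identify $M_5$ with the complement of the diagonal in $M_4\times M_4$. Any two of the five forgetful maps can serve as the two projections.

\begin{prop}\label{prop:five}
Let $\phi\colon\hpi Y\to\Pi_5$ be open, with components $\phi_1,\phi_2\colon\hpi Y\to\Pi_4$. Suppose these factor through pencils $f_1,f_2$ such that $(f_1,f_2)$ is dominant. Then there are algebraically independent morphisms $u_1,u_2\colon Y\to M_4$ and a special automorphism $\psi$ of $\Pi_4$ such that $\phi_i=\psi\circ u_{i*}$ up to conjugacy.
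\end{prop}
\begin{proof}
Let $V$ range over the open normal subgroups of $\Pi_4$ contained in the kernel of $\Pi_4\to H_1(M_4;\Z/4)$. Put $Q=\Pi_4/V$, and let $S_V$ be the compactification of the corresponding cover of $M_4$. It has genus at least three. The images in $Q$ of the three peripheral subgroups are non-trivial and pairwise non-conjugate. Let $Y_V\to Y$ be the Galois cover defined by the kernel of $(\phi_1,\phi_2)\colon\hpi Y\to Q\times Q$. Let $\rho_i\colon\hpi Y_V\to\hpi S_V$ be induced by $\phi_i$.

The preimage of $M_5$ in $S_V\times S_V$ consists of pairs lying in different $Q$-orbits. So, for every $q\in Q$, the map $(x,y)\mapsto(x,qy)$ sends it into $\Conf_2(S_V)$. This gives a homomorphism $\hpi Y_V\to\hpi\Conf_2(S_V)$ with components $\rho_1$ and $q\rho_2$. Proposition~\ref{prop:pairs} applies to it, using the evident finite covers of the two pencils.

For $q=1$ we obtain a curve $C_V$, an isomorphism $\alpha$ and maps $v_1,v_2\colon Y_V\to C_V$. For general $q$, Lemma~\ref{lem:unique} shows that we may take the same $C_V$, $\alpha$ and $v_1$, together with a map $v_2^q$. It satisfies $(v_2^q)^*\alpha=v_2^*\alpha q^*$. By Lemma~\ref{lem:unique} again, $v_2^q=\tau_qv_2$ for a unique automorphism $\tau_q$ of $C_V$, and $\tau_q^*\alpha=\alpha q^*$. We conclude that $Q$ acts faithfully on $C_V$ and that $\alpha$ is equivariant.

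In particular, $C_V/Q$ has genus zero. By the Lefschetz formula, each non-trivial element of $Q$ has equally many fixed points on $C_V$ and on $S_V$. Point stabilisers are cyclic, so the same holds for every non-trivial subgroup. Hence the $Q$-sets of points with non-trivial stabiliser on the two curves are isomorphic. Thus $C_V\to C_V/Q$ has exactly three branch points, with the same inertia groups as $S_V\to S_V/Q$. Identify $C_V/Q$ with $\mathbb P^1$ by matching the branch points with $0,1,\infty$ accordingly.

A deck transformation $\theta$ of $Y_V\to Y$ with image $(q_1,q_2)$ satisfies $\theta^*\rho_i^*=\rho_i^*q_i^*$. By Lemma~\ref{lem:unique}, $v_i\theta=\tau_{q_i}v_i$. So $v_i$ descends to a map $u_i\colon Y\to\mathbb P^1$. Away from the branch points, the $Q$-cover $C_V$ pulls back along $u_i$ to the $Q$-cover of $Y$ defined by $\phi_i$.

If $V'\leqslant V$, then the quotient of $C_{V'}$ by $V/V'$ has first cohomology corresponding to $H^1(S_V)$. Lemma~\ref{lem:unique} identifies this quotient with $C_V$, compatibly with $\alpha$, with the $v_i$, and with the group action. Hence $u_i$ does not depend on $V$, and the $C_V$ form a connected tower of covers of $M_4$ with group $\Pi_4$. The tower is classified by a surjection $\psi\colon\Pi_4\to\Pi_4$, which is an automorphism because $\Pi_4$ is Hopfian. By compactness, $\psi$ sends each peripheral subgroup to a conjugate of itself. The three peripheral generators sum to zero in homology, so their three exponents agree and $\psi$ is special.

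The ramification indices of the tower over $0,1,\infty$ are unbounded, while its pullback to $Y$ is unramified. So $u_i$ omits these three values, and $\phi_i=\psi\circ u_{i*}$ up to conjugacy. Each $u_i$ is a non-constant function on the base of $f_i$, so $u_1$ and $u_2$ are algebraically independent.
\end{proof}

\subsection{Any number of points}
Let $\phi$ be as in Theorem~\ref{thmx:hom}, and put $N=\{1,\dots,n\}$. For each four-element set $I\subset N$, Lemma~\ref{lem:pencil} gives a pencil $f_I$ through which $p_I\phi$ factors.

\begin{lemma}\label{lem:independent}
If $|I\cap I'|=3$, then $(f_I,f_{I'})$ is dominant.
\end{lemma}
\begin{proof}
Suppose not. Then $f=f_I$ and $f_{I'}$ have the same general fibres. Let $J=I\cup I'$, and let $K,K'\leqslant\Pi_J$ be the kernels of $p_I$ and $p_{I'}$. The closure of $p_J\phi(L_f)$ is finitely generated and normal in an open subgroup of $K$. It lies in $K\cap K'$, which has infinite index in $K$. By Lemma~\ref{lem:free}(2) it is trivial. So $p_J\phi$ factors through the completion $O$ of the orbifold group of $f$.

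In case (a), on a dense open subset of $Y$ the map $p_J\phi$ factors through the group of an affine curve. It therefore kills $H^2(\Pi_J;\QQ_\ell)$. But $H^{n-3}(\Pi_N;\QQ_\ell)$ lies in the ideal generated by these classes, contradicting non-degeneracy.

In case (b), the kernel of $O\to\Pi_I$ is finitely generated and has infinite index. It is infinite, as it maps onto an open subgroup of $K$. This contradicts Lemma~\ref{lem:free}(2), applied to a torsion-free open subgroup of $O$.
\end{proof}

\begin{prop}\label{prop:morphism}
There are a morphism $u\colon Y\to M_n$ and $\lambda\in\hZ^\times$ such that:
\begin{enumerate}
\item for each four-element set $I$, we have $p_I\phi=\Psi_I\,p_Iu_*$ with $\Psi_I$ special of exponent $\lambda$;
\item $\phi^*=\lambda u^*$ on $H^1(M_n;\hZ)$;
\item $u$ is dominant if $n=5$, or if $\phi^*\colon H^{n-3}(\Pi_n;\QQ_\ell)\to H^{n-3}(Y;\QQ_\ell)$ is non-zero.
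\end{enumerate}
\end{prop}
\begin{proof}
Proposition~\ref{prop:five} and Lemma~\ref{lem:independent} give $p_I\phi=\Psi_Iu_{I*}$, with $u_I\colon Y\to M_I$ a morphism and $\Psi_I$ special. By Lemma~\ref{lem:scalar}, $u_I$ and the exponent do not depend on the auxiliary fifth point. The exponents for $I$ and $I'$ agree when $|I\cap I'|=3$, so they all equal one $\lambda$. Consequently, every multiplicative relation between units pulled back from the spaces $M_I$ holds for the corresponding units on $Y$, up to a constant.

Fix distinct $j,k\geq4$. The functions $x_j$, $x_k$, $x_j/x_k$ and $(1-x_j)/(1-x_k)$ are four forgetful maps to $M_4$. Let $a,b,c,d\colon Y\to M_4$ be the corresponding morphisms $u_I$. Then
\[c=\kappa\,\frac ab,\qquad d=\kappa'\,\frac{1-a}{1-b},\qquad b(1-c)=\kappa''(1-b)(1-d)\]
for non-zero constants $\kappa,\kappa',\kappa''$. Thus $b-\kappa a=\kappa''\bigl((1-b)-\kappa'(1-a)\bigr)$. Since $a$ and $b$ are algebraically independent, $\kappa=\kappa'=1$. As $c$ omits the value $1$, the function $a-b$ vanishes nowhere.

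So $u=(u_{\{1,2,3,j\}})_{j\geq4}$ takes values in $M_n$, and (2) holds on the classes of $x_j$, $1-x_j$ and $1-x_j/x_k$. These classes span. Lemma~\ref{lem:scalar} now gives $u_I=p_Iu$ for every $I$, which proves (1).

For $n=5$, the map $u=(a,b)$ is dominant. In general, (2) gives $\phi^*=\lambda^{n-3}u^*$ on $H^{n-3}$. This group is spanned by classes of holomorphic forms of top degree, whose pullbacks vanish unless $u$ is dominant.
\end{proof}

\section{Properties of Dehn twists}\label{sec:twists}

Throughout this section $|N|\geq5$, and \emph{conjugate} refers to the profinite group unless stated otherwise.

\subsection{Lifts of a twist}\label{subsec:lifts}
Fix $i\in N$ and a Dehn twist $\bar T\in\Gamma_{N-i}$. Its curve cuts the sphere punctured at $N-i$ into two sides, $a$ and $b$, each containing at least two punctures. Let $F_a$ and $F_b$ be their fundamental groups. The twist $\bar T$ has two commuting lifts $T_a,T_b\in\Gamma_N$, which are Dehn twists with $i$ placed on side $a$ or side $b$. The element $c=T_aT_b^{-1}$ pushes $i$ around the curve. The preimage of $\langle\bar T\rangle$ in $\Gamma_N$ is
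\[\mathcal E=(F_a\times\langle T_a\rangle)\ast_{\langle T_a,T_b\rangle}(F_b\times\langle T_b\rangle),\]
and the preimage of $\cl{\bar T}$ in $\Pi_N$ is its completion $\widehat{\mathcal E}$. The classes of $T_a$ and $T_b$ in $H_1(\Pi_N)$ generate a copy of $\hZ^2$. If $j$ is a point on side $b$, then $p_{N-j}$ is injective on $\widehat F_a$, and symmetrically.

\begin{lemma}\label{lem:tree}
Let $t\in\Pi_N$ satisfy $p_{N-i}(t)=\bar T^\nu$, where $\nu$ generates an open subgroup of $\hZ$.
\begin{enumerate}
\item Every element of $K_i$ commuting with $t$ is conjugate into $\widehat F_a$ or $\widehat F_b$.
\item If $t$ centralises a non-abelian finitely generated free profinite subgroup $L\leqslant K_i$, then $t$ is conjugate to $T_a^\nu$ or $T_b^\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\widehat{\mathcal E}$ acts on the standard profinite tree of the amalgam. We use two facts from \cite[\S4.1]{Rib}: a non-empty fixed set is a profinite subtree, and a group acting freely has cohomological dimension at most one.

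We claim that if $e\neq1$ fixes a vertex, then its centraliser in $\widehat{\mathcal E}$ fixes a vertex. The subgroup $\cl c$ is malnormal in $\widehat F_b$. So an element fixing two edges at a vertex of type $b$ is conjugate into $\cl{T_b}$, and likewise for $a$. By homology, $e$ is not conjugate into both $\cl{T_a}$ and $\cl{T_b}$; say it is not conjugate into $\cl{T_b}$. If the fixed tree of $e$ is a single vertex, the claim is clear. Otherwise, each of its vertices of type $b$ lies on exactly one of its edges. Collapsing every edge to its end of type $a$ is then a continuous map onto a profinite graph without edges. By connectedness, $e$ fixes exactly one vertex of type $a$. This proves the claim.

Let $1\neq h\in K_i$ commute with $t$, and choose a prime $\ell$ at which $h$ is non-trivial. The $\ell$-parts of $h$ and $t$ generate $\Z_\ell^2$, which cannot act freely. By the claim, $h$ and $t$ fix a common vertex. This proves (1).

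In (2) it follows that $t$ fixes a vertex. By the claim, $t$ and $L$ fix a common vertex. After conjugating, and possibly exchanging $a$ and $b$, we have $L\leqslant\widehat F_a$ and $t=xT_a^\nu$ with $x\in\widehat F_a$. The element $x$ commutes with $L$, which has trivial centre. If $x\neq1$, then $\widehat F_a$ contains $\Z_\ell^2$ for some $\ell$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:brunnian}
Let $t\in\Pi_N$. Suppose that some $p_{N-i}(t)$ is conjugate to $\bar T^{\lambda k}$, with $\bar T$ a Dehn twist, $\lambda\in\hZ^\times$ and $k\geq1$. Then no non-trivial element of $B_N$ commutes with $t$.
\end{corollary}
\begin{proof}
The normal subgroup $B_N$ meets $\widehat F_a$ and $\widehat F_b$ trivially. Apply Lemma~\ref{lem:tree}(1).
\end{proof}

Every Dehn twist $T\in\Gamma_N$ maps to a Dehn twist in some $\Gamma_{N-i}$. So the corollary applies to all conjugates of $T^{\lambda k}$.

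\begin{corollary}\label{cor:roots}
Let $|N|\geq4$, let $T\in\Gamma_N$ be a Dehn twist, and let $\lambda\in\hZ^\times$. If $x$ and $x'$ are conjugates of $T^\lambda$ with $x^k=x'^k$ for some $k\geq1$, then $x=x'$.
\end{corollary}
\begin{proof}
For $|N|=4$ this follows from Lemma~\ref{lem:free}(1). For larger $N$, induction shows that $x^{-1}x'\in B_N$. This element commutes with $x^k$, so it is trivial by Corollary~\ref{cor:brunnian}.
\end{proof}

\subsection{Extending homomorphisms}

\begin{prop}\label{prop:extend}
Let $U\leqslant\Pi_N$ be open and let $\Phi\colon U\to\Pi_N$ be a homomorphism. Suppose that for every $i\in N$ we have $p_{N-i}\Phi=\Psi_i\,p_{N-i}$ on $U$, where $\Psi_i$ is a special automorphism of exponent $\lambda$. Then $\Phi$ extends to a special automorphism of $\Pi_N$ of exponent $\lambda$.
\end{prop}
\begin{proof}
\emph{Step 1: images of twists.}
Let $T$ be a Dehn twist with $T^k\in U$, where $k\geq1$. Choose $i$ on a side of its curve containing at least three points, and choose $j$ on the other side. In the notation of \S\ref{subsec:lifts} we may write $T=T_a$. The element $t=\Phi(T^k)$ maps to a conjugate of $\bar T^{\lambda k}$ in $\Pi_{N-i}$. It centralises $\Phi(U\cap\widehat F_a)\leqslant K_i$. This group is non-abelian, finitely generated and free, because $p_{N-j}\Phi$ is injective on $U\cap\widehat F_a$. By Lemma~\ref{lem:tree}(2), $t$ is conjugate to $T_a^{\lambda k}$ or $T_b^{\lambda k}$.

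The forgetful maps jointly detect $H_1(\Pi_N)$, so $t$ has class $\lambda k[T]$. Hence $t$ is conjugate to $T^{\lambda k}$. By Corollary~\ref{cor:roots}, there is a unique conjugate $\Theta(T)$ of $T^\lambda$ with $\Theta(T)^k=\Phi(T^k)$, and it is independent of $k$. The same corollary shows that:
\begin{enumerate}
\item[(i)] $p_{N-i}\Theta(T)=\Psi_i\,p_{N-i}(T)$ for every $i$;
\item[(ii)] $\Theta(T)$ and $\Theta(T')$ commute whenever $T$ and $T'$ do;
\item[(iii)] $\Theta(\gamma T\gamma^{-1})=\Phi(\gamma)\Theta(T)\Phi(\gamma)^{-1}$ for $\gamma\in U\cap\Gamma_N$.
\end{enumerate}

\smallskip\noindent\emph{Step 2: relations.}
Consider a lantern relator. As $|N|\geq5$, some boundary curve of its four-holed sphere is non-peripheral. The twist $T$ about that curve commutes with every twist in the relator. If we apply $\Theta$ to each letter, the resulting element lies in $B_N$ by (i), and commutes with $\Theta(T)$ by (ii). It is therefore trivial, by Corollary~\ref{cor:brunnian}. By Theorem~\ref{thm:Luo}, $\Theta$ extends to a homomorphism $\Psi\colon\Pi_N\to\Pi_N$, and $p_{N-i}\Psi=\Psi_i\,p_{N-i}$.

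For $\gamma\in U\cap\Gamma_N$, the element $\Psi(\gamma)^{-1}\Phi(\gamma)$ lies in $B_N$. It commutes with every $\Theta(T)$ by (iii), so it is trivial. Thus $\Psi$ extends $\Phi$.

\smallskip\noindent\emph{Step 3: bijectivity.}
Since $\Pi_N$ is Hopfian and $\Psi_i$ is onto, it suffices to show that $\Psi(K_i)=K_i$. Choose peripheral generators $y_j$ of $K_i$, for $j\in N-i$, whose product is trivial. As $\Pi_N$ is the product of $K_i$ and the centraliser of $y_j$, the element $\Psi(y_j)$ is conjugate to $y_j^\lambda$ inside $K_i$.

Suppose $\Psi(K_i)$ lies in an open subgroup $K'\leqslant K_i$. It corresponds to a finite cover of the punctured sphere. Each $\Psi(y_j)$ singles out an unramified puncture of the cover lying over $j$, and the classes of these punctures sum to zero in $H_1(K')$. The only relation between the punctures of a connected surface is that all of them sum to zero. So the cover has no other punctures, and $K'=K_i$.
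\end{proof}

\section{Open homomorphisms}\label{sec:hom}

In this section we prove Theorem~\ref{thmx:hom}. It remains to compare the kernels of $\phi$ and $u_*$. In the next two lemmas $|N|\geq5$, the homomorphism $\phi\colon\hpi Y\to\Pi_N$ is open, and $u\colon Y\to M_N$ is a morphism. We assume that
\begin{equation}\label{eq:faces}
p_{N-i}\phi=\Psi_i\,p_{N-i}u_*\qquad\text{for all }i\in N,
\end{equation}
with $\Psi_i$ special of exponent $\lambda$. In particular, $\phi(g)\in B_N$ if and only if $u_*(g)\in B_N$.

\subsection{Finitely generated kernels}

\begin{lemma}\label{lem:fg}
If $\ker\phi$ is finitely generated, then $\ker\phi\leqslant\ker u_*$.
\end{lemma}
\begin{proof}
The group $L=u_*(\ker\phi)$ is finitely generated and lies in $B_N$. Choose distinct $i,j,k\in N$, and choose $y\in\hpi Y$ such that $\phi(y)$ is a positive power of $T_{ik}$. By \eqref{eq:faces}, $x=u_*(y)$ lies in $K_i$ and $p_{N-j}(x)$ generates a copy of $\hZ$. Since $x$ normalises $L$, Lemma~\ref{lem:free}(3) gives $L=1$.
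\end{proof}

\subsection{Dominant morphisms}

\begin{lemma}\label{lem:dominant}
If $u$ is dominant, then $u_*$ is open and $\ker u_*\leqslant\ker\phi$.
\end{lemma}
\begin{proof}
The map $\pi_1Y\to\Gamma_N$ has image of finite index. So $u_*$ is open, and its kernel is the closure of the kernel $R$ of the discrete map. We must show that $\phi(R)=1$, and for this we may shrink $Y$.

Fix $i\in N$. We may assume that $p_{N-i}u$ is a locally trivial fibration $Y\to Z$ with connected fibres, followed by a finite covering of a dense open subset of $M_{N-i}$. Let $L\trianglelefteq\pi_1Y$ be the image of the fundamental group of a fibre. We will show that
\begin{equation}\label{eq:fibre}
\phi(L\cap R)=1.
\end{equation}
This suffices. Indeed, $\phi(R)\leqslant K_i$ then commutes with $\phi(L)\leqslant K_i$. The closure of $\phi(L)$ is finitely generated and normal in an open subgroup of $K_i$. It is non-trivial by \eqref{eq:faces}, since $u_*(L)$ is dense in an open subgroup of $K_i$. By Lemma~\ref{lem:free} it is open and has trivial centraliser in $K_i$.

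\smallskip\noindent\emph{Step 1: a degeneration.}
Choose an algebraic curve in $Z$ with an end converging to a general point of a boundary divisor of $\overline M_{N-i}$. Let $\bar T$ be the Dehn twist of this divisor. Let $\mathcal Y^*$ be the restriction of $Y$ to a small punctured disc at this end. Then $H=\pi_1\mathcal Y^*$ maps to $\pi_1Y$ with image containing $L$, and $u_*(H)$ lies in the group $\mathcal E$ of \S\ref{subsec:lifts}. By resolution of singularities, $\mathcal Y^*$ is the complement of a normal crossings divisor in a manifold which is proper over the disc, and on which $u$ extends to a map to $\overline M_N$.

Call an element of $H$ a \emph{meridian} if it is a positive loop around a component of the central fibre. Call two meridians \emph{adjacent} if they are such loops in one local fundamental group at a point of the central fibre. Adjacent meridians commute. Tubes around the components cover $\mathcal Y^*$, whose universal cover is connected. Hence any two meridians are joined by a chain of adjacent ones. Every meridian $h$ maps to a positive power of $\bar T$ in $\Gamma_{N-i}$. By \eqref{eq:faces}, Corollary~\ref{cor:brunnian} applies to $\phi(h)$.

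\smallskip\noindent\emph{Step 2: a tree.}
The fibre of $\overline M_N$ over the chosen boundary point is a pair of lines meeting in a node. The local fundamental group is $\langle T_a,T_b\rangle$ at the node. It is $\langle T_a,T_{ij}\rangle$ or $\langle T_b,T_{ij}\rangle$ at the marked point $j$, and $\langle T_a\rangle$ or $\langle T_b\rangle$ elsewhere. Let $\mathcal T$ be the graph whose vertices are the $\mathcal E$-conjugates of these twists, and whose edges are the $\mathcal E$-conjugates of these pairs. It is the Bass--Serre tree of $\mathcal E$ with leaves attached, so it is a tree.

For a meridian $h$ we have $u_*(h)=T^xT'^y$, where $\{T,T'\}$ is an edge of $\mathcal T$ and $x,y\geq0$ are not both zero. Let $z(h)\in\mathcal T$ be the point of this edge with barycentric coordinates proportional to $(x,y)$. It depends only on $u_*(h)$. Adjacent meridians give points in a common closed edge.

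\smallskip\noindent\emph{Step 3: shortening a chain.}
Let $g\in H$ satisfy $u_*(g)=1$. Choose a chain of adjacent meridians $h_0,\dots,h_r$ with $h_r=gh_0g^{-1}$, so that $z(h_0)=z(h_r)$. Consecutive terms have two properties: their images under $\phi$ commute, and their points lie in a common closed edge.

If $r\geq2$, choose $0<s<r$ with $z(h_s)$ as far as possible from $z(h_0)$. Since $\mathcal T$ is a tree, the points $z(h_{s-1})$, $z(h_s)$ and $z(h_{s+1})$ lie in one closed edge. So $u_*(h_{s-1})$ and $u_*(h_{s+1})$ commute, and hence $\phi([h_{s-1},h_{s+1}])\in B_N$. This element commutes with $\phi(h_s)$, so it is trivial by Corollary~\ref{cor:brunnian}. We may therefore delete $h_s$ and retain both properties.

Repeating this, we find that $\phi(h_0)$ and $\phi(h_r)$ commute. Then $\phi(h_0^{-1}h_r)\in B_N$ commutes with $\phi(h_0)$, and so is trivial. This says that $\phi(g)\in B_N$ commutes with $\phi(h_0)$. A last application of Corollary~\ref{cor:brunnian} gives $\phi(g)=1$, which proves \eqref{eq:fibre}.
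\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thmx:hom}]
Let $u$ and $\lambda$ be given by Proposition~\ref{prop:morphism}. Part (3) of that proposition gives the assertions about dominance. We show by induction on $|J|\geq4$ that, for every $J\subseteq\{1,\dots,n\}$,
\[p_J\phi=\Psi_J\,p_Ju_*\]
with $\Psi_J$ special of exponent $\lambda$. For $|J|=4$ this is Proposition~\ref{prop:morphism}(1). For $|J|\geq5$, the inductive hypothesis says that $p_J\phi$ and $p_Ju$ satisfy \eqref{eq:faces}.

In case (a), $p_Ju$ is dominant. By Lemma~\ref{lem:dominant}, $p_J\phi=\Phi\,p_Ju_*$ for a homomorphism $\Phi$ defined on an open subgroup of $\Pi_J$. Proposition~\ref{prop:extend} extends $\Phi$ to the required $\Psi_J$.

In case (b), the kernel of $p_J\phi$ is finitely generated, since $\ker\phi$ and $\ker p_J$ are. By Lemma~\ref{lem:fg}, $p_Ju_*=\Phi\,p_J\phi$ with $\Phi$ defined on an open subgroup. Proposition~\ref{prop:extend} extends $\Phi$ to a special automorphism of exponent $\lambda^{-1}$, and we let $\Psi_J$ be its inverse.

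Taking $J=\{1,\dots,n\}$ proves existence. Suppose now that $\sigma u_*$ and $\sigma'u'_*$ are both conjugate to $\phi$. As $\GT$ acts on $H^1$ by scalars, Lemma~\ref{lem:scalar} gives $p_Iu=p_Iu'$ for every four-element set $I$. Hence $u=u'$. Then $\sigma^{-1}\sigma'$ agrees with an inner automorphism on an open subgroup, and so $\sigma=\sigma'$.
\end{proof}

\section{The isomorphism problem for open subgroups}\label{sec:iso}

\begin{proof}[Proof of Theorem~\ref{thmx:iso}]
Choose an open normal subgroup $U_0$ of $U$ with $U_0\leqslant\Pi_m$ and $\phi(U_0)\leqslant\Pi_n$. Comparing cohomological dimensions gives $m=n$. Write $U_0=\hpi Y$ for a finite cover $Y$ of $M_n$. By Theorem~\ref{thmx:hom}(b), we have $\phi|_{U_0}=\Psi u_*$ for a morphism $u\colon Y\to M_n$ and some $\Psi\in\Aut(\Pi_n)$.

The variety $Y$ is aspherical with good fundamental group. Restriction to an open subgroup is injective on $\QQ_\ell$-cohomology. Hence $\phi^*\colon H^{n-3}(\Pi_n;\QQ_\ell)\to H^{n-3}(Y;\QQ_\ell)$ is injective, and $u$ is dominant by Proposition~\ref{prop:morphism}(3). The discrete map $\pi_1Y\to\Gamma_n$ thus has image of finite index. It is injective because $\pi_1Y$ is residually finite. By Theorem~\ref{thm:Kor}, it is the restriction of an automorphism of $\Gamma_n$. Therefore $\phi|_{U_0}$ extends to some $\Psi'\in\Aut(\Pi_n)$.

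Let $x\in U$. The elements $\phi(x)$ and $\Psi'x\Psi'^{-1}$ of $\Aut(\Pi_n)$ act in the same way on the open subgroup $\phi(U_0)$, so they are equal. The element $\Psi'$ is unique for the same reason.

Finitely generated groups have the same finite quotients exactly when their completions are isomorphic \cite{DFPR}, so (1) follows. For (2), $\Aut(U)$ is the normaliser of $U$ in $\Aut(\Pi_n)$. This normaliser has finite index, because $\hMod_n$ has finitely many open subgroups of each index. Its intersection with $\hMod_n$ contains $U$ with finite index.
\end{proof}

\section{Profinite rigidity}\label{sec:rigid}

\begin{proof}[Proof of Theorem~\ref{thmx:rigid}]
Let $\phi\colon\widehat G\to\overline\Lambda\leqslant\hMod_n$ be an isomorphism. Replacing $Y$ by a finite cover, we may assume that $G_0=\pi_1Y$ is normal in $G$ and that $\phi(G_0)\leqslant\Pi_n$. By Theorem~\ref{thmx:hom}(b), after conjugating $\phi$ by an element of $\Aut(\Pi_n)$, its restriction to $G_0$ is $u_*$ for a morphism $u\colon Y\to M_n$. This replaces $\Lambda$ by a $\GT$-conjugate.

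By Proposition~\ref{prop:morphism}(3), $u$ is dominant. This is immediate for $n=5$, and for $n\geq6$ it follows from asphericity and goodness as in the previous section. So $\phi(G_0)$ has finite index in $\Gamma_n$.

For $g\in G$, the element $\phi(g)$ normalises $\phi(G_0)$. By Theorem~\ref{thm:Kor} it equals, in $\Aut(\Pi_n)$, a possibly orientation-reversing mapping class. Orientation-reversing classes map non-trivially to $\GT$, so $\phi(g)\in\Mod_n$. Thus $\phi(G)$ is a finite index subgroup of $\Mod_n$ with closure $\overline\Lambda$, and hence $\phi(G)=\Lambda$. As $G$ is residually finite, $G\cong\Lambda$.

It remains to check that each of the four Artin groups is conjugate in $\Mod_n$ to all of its $\GT$-conjugates. The central quotients of $\cala_{n-2}$ and $\calb_{n-2}$, and the group $\widetilde\calc_{n-3}$, are the subgroups fixing one, two and three marked points, respectively. The group $\widetilde\cala_{n-3}$ is the normal closure of a standard half twist in the subgroup fixing two marked points \cite{CC}. Every element of $\GT$ has a representative which sends each standard half twist $s$ to a $\Pi_n$-conjugate of $s^\lambda$, for some $\lambda\in\hZ^\times$ \cite{Dri,HS}. Such a representative preserves the closures of all four subgroups.
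\end{proof}

\end{document}
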